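\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\title{Sublinear-Time Nearest Neighbor Search\\ at the Information-Theoretic Space Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a high-dimensional pointset can be compressed almost to the smallest size that permits approximate nearest neighbor search, and still be searched in sublinear time. For $c>1$ let $\kappa=(1-1/c^2)^{-2}$. For every $\gamma>0$, any $n$ points in Euclidean space have a sketch of $(\kappa+\gamma)\log_2 n$ bits per point that answers $c$-approximate nearest neighbor queries in time $n^{1-\Omega(1)}$, without access to the points. With $(\kappa-\gamma)\log_2 n$ bits per point the task is impossible in any amount of time. A second sketch, with $O(\kappa\log n)$ bits per point, has query exponent arbitrarily close to $1-1/\kappa$, the exponent of the best hashing-based data structure of near-linear size~\cite{ALRW17}. As $c\to1$ its size is also optimal up to a factor of $1+o(1)$. Earlier worst-case sketches with $O(\log n)$ bits per point needed at least linear query time.
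\end{abstract}

\section{Introduction}

Systems for large-scale similarity search do two things to their data. They \emph{compress} each point into a short code, so that the data set fits in fast memory, and they \emph{index} the codes, so that a query reads only a few of them. Product Quantization with an inverted file~\cite{JDS11,JDJ17} handles billions of points in this way, with codes that are not much longer than the identifiers of the points. Such methods have no worst-case guarantees. It is natural to ask how short the codes can be on arbitrary data, and whether codes that short can be searched without a scan.

Provable methods have treated the two tasks separately. On the compression side, dimensionality reduction~\cite{JL84} gives $O(\epsilon^{-2}\log^2n)$ bits per point for approximation $1+\epsilon$ and coordinates of $O(\log n)$ bits. Indyk and Wagner~\cite{IW17,IW22} reduced this to $O(\epsilon^{-2}\log n)$ for distances within the data set. QuadSketch, due to Indyk, Razenshteyn and Wagner~\cite{IRW17}, comes close to that bound with a practical algorithm. For new query points, Indyk and Wagner~\cite{IW18} obtained $O(\epsilon^{-2}\log(1/\epsilon)\log n)$ bits per point, and a lower bound of $\Omega(\epsilon^{-2}\log n)$ when the failure probability is polynomially small. All these sketches take at least linear time to find a neighbor in the worst case.

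On the indexing side, Andoni, Laarhoven, Razenshteyn and Waingarten~\cite{ALRW17} achieve space $n^{1+o(1)}$ and query time $n^{(2c^2-1)/c^4+o(1)}$ for approximation $c$, and prove this optimal in a model of hashing-based algorithms. Function inversion improves the exponent somewhat~\cite{McC24} (see also~\cite{DGYZ26}). These data structures keep the points themselves, as well as an index with an overhead of $n^{o(1)}$ per point.

For \emph{random} data the tradeoff between storage and identification is understood through information theory~\cite{Tun09,ICW15}. The codes used there rely on the data points being independent samples.

\paragraph{Our results.}
We give a sketch that is also an index, works for every pointset, and has the optimal size, including the leading constant. The problem turns out to have a threshold at
\[ \kappa\log_2 n \ \text{ bits per point,}\qquad \kappa=\kappa(c)=\left(1-1/c^2\right)^{-2}. \]
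For any smaller constant there is no sketch, and for any larger constant there is one with polynomially sublinear query time. The count includes the $\log_2n$ bits that name the point. For example, $\kappa(2)=16/9$, and $\kappa(1+\epsilon)\sim1/(4\epsilon^2)$. With a constant factor more space we recover the query exponent of~\cite{ALRW17}, which equals $1-1/\kappa$. We also determine how many bits are saved if the sketch may return a shortlist for later re-ranking.

The lower bound comes from random data, and is essentially the converse of Tuncel~\cite{Tun09} specialized to our problem. Our contribution is the upper bounds. They build on the idea of data-dependent hashing~\cite{AR15,ALRW17}, which alternates Gaussian filters~\cite{BDGL16} with moving the origin toward dense parts of the data. There, a center is stored at each node of a tree. This is unaffordable here: our codes are longer than $\log_2n$ bits, so every point eventually has a node to itself, and even one pointer to a center would exceed the budget.

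Instead, we move the center of a point toward \emph{potential queries} that its code has so far failed to rule out. The code already written then almost identifies that query. A double counting argument shows that its rank among the selected queries still consistent with the code takes very few bits. The same argument bounds the inverted lists that let us decode these ranks in sublinear time.

\section{Formal Statement of Results}
\label{s:formal}

\paragraph{Preliminaries.}
The input is a pointset $X=\{x_1,\ldots,x_n\}\subset\Z^d$ with the Euclidean distance. Data points and queries have $B$-bit coordinates, and we assume only that $B+\log d\le n^{o(1)}$. A randomized algorithm turns $X$ into a bit string, the \emph{sketch}, which includes all the random bits needed to read it. The query algorithm gets a point $q$ and the sketch, but not $X$. An index $i$ is a \emph{$c$-approximate nearest neighbor} if $\norm{q-x_i}\le c\min_j\norm{q-x_j}$. Guarantees hold for every query chosen independently of the random bits.

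Logarithms are in base $2$, and ``with high probability'' means with probability $1-n^{-\Omega(1)}$. The parameters $c$ and $\gamma$ are constants and $n$ is sufficiently large. Query times are on a word RAM and omit an additive $dn^{o(1)}$ for reading and projecting $q$. All our sketches are constructed in polynomial time.

\paragraph{The threshold.}
Our main theorem is the following.

\begin{theorem}\label{thm:main}
For every $c>1$ and $\gamma>0$ there is $\rho<1$ such that every pointset has a sketch of $(\kappa+\gamma)n\log n$ bits that returns a $c$-approximate nearest neighbor with high probability in time $n^\rho$.
\end{theorem}

The constant $\kappa$ cannot be improved, by the case $L=1$ of the next theorem.

\begin{theorem}\label{thm:lower}
Let $d=\omega(\log n)$. Suppose that for all pointsets and queries in $\{0,1\}^d$, a sketch yields a list of at most $L$ indices that contains a $c$-approximate nearest neighbor with probability at least $s$. Then its worst-case size is at least $(s\kappa-o(1))\,n\log(n/L)-O(n)$ bits.
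\end{theorem}

On $\{0,1\}^d$ the Hamming distance is the squared Euclidean distance. Hence all our theorems also hold for the Hamming distance, with $\kappa=(1-1/c)^{-2}$.

\paragraph{Faster queries.}
In Theorem~\ref{thm:main}, $\rho$ tends to $1$ as $\gamma\to0$. Slightly more space gives the exponent of~\cite{ALRW17}.

\begin{theorem}\label{thm:fast}
For every $c>1$ and $\gamma>0$, every pointset has a sketch of $(\kappa+O(\kappa^{2/3}))\,n\log n$ bits that returns a $c$-approximate nearest neighbor with high probability in time $n^{1-1/\kappa+\gamma}$. The constant in the $O(\cdot)$ is absolute.
\end{theorem}

\paragraph{Shortlists.}
In practice the sketch often produces candidates that are re-ranked using the full vectors, kept in slower storage. The next bound is $\kappa\log(n/L)$ bits per point for a list of length $L$, up to the terms in $\gamma$. It is therefore tight by Theorem~\ref{thm:lower}.

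\begin{theorem}\label{thm:list}
For every $c>1$, $\gamma>0$ and $\theta\in[0,1]$, every pointset has a sketch of $(\kappa-\theta(\kappa-1)+\gamma)\,n\log n$ bits that returns, in time $n^{1-\theta/\kappa+\gamma}$, a list of at most $n^{\theta(1-1/\kappa)+\gamma}$ indices which contains a $c$-approximate nearest neighbor with high probability.
\end{theorem}

Table~\ref{tbl:comparison} compares these bounds with earlier ones. Our results are asymptotic: the construction time is a polynomial whose degree is large and depends on $c$ and $\gamma$, and we make no claim of practicality. We also leave open whether the constant $\kappa$ and the exponent $1-1/\kappa$ can be attained together for a fixed $c$.

\begin{table}[t]
\caption{Worst-case bounds for $c=1+\epsilon$ with small $\epsilon$, $B=O(\log n)$ and $d\le n^{o(1)}$. The guarantee of~\cite{IRW17} is for queries compressed together with the data.}
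\label{tbl:comparison}
\begin{center}
\begin{small}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\hline
\textsc{Reference} & \textsc{Bits per point} & \textsc{Query time}\\
\hline
\cite{IRW17} & $O(\epsilon^{-2}\log n\,(\log\log n+\log(1/\epsilon)))$ & at least linear\\
\cite{IW18} & $O(\epsilon^{-2}\log(1/\epsilon)\log n)$ & at least linear\\
\cite{ALRW17} & $n^{o(1)}$ & $n^{1-1/\kappa+o(1)}$\\
\cite{McC24} & $n^{o(1)}$ & $n^{1-5/(4\kappa+1)+o(1)}$\\
\hline
Theorem~\ref{thm:main} & $(\kappa+\gamma)\log n$ & $n^{1-\Omega(1)}$\\
Theorem~\ref{thm:fast} & $(1+O(\epsilon^{2/3}))\,\kappa\log n$ & $n^{1-1/\kappa+\gamma}$\\
Theorem~\ref{thm:lower} & at least $(\kappa-o(1))\log n$ & any\\
\hline
\end{tabular}
\end{small}
\end{center}
\end{table}

\section{The Compression Scheme}
\label{s:scheme}

Steps 1 and 2 split the pointset into cells in which only a bounded range of distances matters. Steps 3 and 4 encode a cell, and account for almost all the bits. Step 5 stores a few exceptional points exactly. Together these steps produce a shortlist, and Step 6 lets the query choose from it.

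\paragraph{Parameters.}
The constants are chosen in the following order.
\begin{enumerate}
\item A small $\eta\in(0,\frac1{10})$ such that $c_0=c/(1+\eta)^{10}>1$, and a number $\kappa_1$ with $\kappa(c_0)<\kappa_1\le\kappa+1$. Thus $\kappa_1$ can be arbitrarily close to $\kappa$. Put $\alpha=1-1/c_0^2$ and $c_1=(1+\eta)^3c_0$.
\item A number $\theta\in[0,1]$ and a small $\delta>0$. Put $\sigma=\kappa_1-\theta(\kappa_1-1)$ and $m=\lceil n^\delta\rceil$. The notation $O(\delta)$ hides a constant that depends only on $c$.
\item A large $\Delta\ge64c/\eta$, specified in Lemma~\ref{lmm:time}. Put $\zeta=32c/(\eta\Delta)$.
\item A number $\xi\in(0,\alpha/2)$ so small that
\begin{equation}\label{eq:xi}
(1-\xi)(\alpha-2\xi)^2/(1+2\xi)^2>1/\kappa_1 .
\end{equation}
\end{enumerate}
Let $J=\lceil4\Delta^4/\xi^2\rceil$, let $M$ be the largest power of two with $M^{6J}\le m$, and let $p=M^{-1/\kappa_1}$. Note that $M=n^{\Omega(1)}$.

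\paragraph{Step 1: Projection and landmarks.}
Multiply the points, and later the query, by a random sign matrix with $k=\Theta(\eta^{-2}\log n)$ rows and $O(\log n)$-wise independent entries. With high probability each distance from the query to a data point is multiplied by a factor between $\sqrt k/(1+\eta)$ and $\sqrt k(1+\eta)$~\cite{CW09}. The seed has $n^{o(1)}$ bits. If several points coincide, keep one. From now on $X\subset\Z^k$ and $q\in\Z^k$, all nonzero distances lie in $[1,\Phi]$ with $\log\Phi=n^{o(1)}$, and it suffices to achieve approximation $(1+\eta)^8c_0$.

Using the greedy hitting set algorithm, choose a set $S\subseteq X$ of $O((n/m)\log n)$ \emph{landmarks} that contains, for every $x\in X$, one of the $m$ data points nearest to $x$. (If $|X|\le m$, take $S=X$.) Let $R_x$ be the distance from $x$ to $S$. For an integer $j$, \emph{class} $j$ consists of the points with $8c\,2^j\le R_x<16c\,2^j$. When working with class $j$ we measure lengths in units of $2^j$. In these units,
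\begin{equation}\label{eq:sparse}
\text{a ball of radius less than $4c$ contains fewer than $m$ points of the class.}
\end{equation}
Indeed, otherwise any point $x$ of the class in that ball would have $R_x<8c$.

\paragraph{Step 2: Randomly shifted grid.}
Partition each class by a uniformly shifted grid of side $\Delta/(2\sqrt k)$. Each cell has diameter $\Delta/2$ and is encoded separately, with the origin placed at its bottom-left corner. For a cell with fewer than $m^3$ points we just list their indices. In Steps 3 and 4 we consider a cell with $N\ge m^3$ points.

A \emph{probe} is a pair $Q=(b,r)$, where $b\in(\eta/\sqrt k)\Z^k$, $\norm b\le\Delta$, and $r\in[1,\Delta]$ is a power of $1+\eta$. It represents a query together with a guess of its distance. There are $O(\Delta/\eta)^k=n^{O(1)}$ probes. A point is \emph{near} $Q$ if it is within distance $c_0r$ of $b$.

\paragraph{Step 3: Quantization.}
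We will use the following operation repeatedly. A \emph{codebook} consists of $M$ independent standard Gaussian vectors $g_1,\ldots,g_M\in\R^k$. Let $t=\sqrt{2(1-\xi)\ln M}$. To quantize a point $x$ around a \emph{center} $\mu$, let $e$ be the unit vector in the direction of $x-\mu$ (arbitrary if $x=\mu$). Let $a$ be the first index with $\ip{g_a}{e}\in[t,t+1]$, or $a=1$ if there is none. Let $\lambda$ be $\norm{x-\mu}$ rounded down to a multiple of $1/\lceil\log n\rceil$. The result is the pair $(a,\lambda)$. A probe $(b,r)$ \emph{accepts} it if
\begin{equation}\label{eq:test}
\lambda^2+\norm{b-\mu}^2-\frac{2\lambda}{t}\ip{g_a}{b-\mu}\le r^2+\xi .
\end{equation}
The left-hand side is an estimate of $\norm{x-b}^2$.

\paragraph{Step 4: Recentering.}
Put $N_0=N/m^3$ and
\[ h=\lfloor\theta\log_MN_0\rfloor,\qquad h'=\lfloor\log_MN_0\rfloor,\qquad K=\lfloor\sigma\log_MN_0\rfloor,\qquad L_\ell=MNp^\ell . \]
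Then $h\le h'\le K=O(1)$. Every point $x$ starts with center $\mu_x=0$ and an empty code. In each round $\ell=0,\ldots,K-1$ it either appends one symbol to its code or is \emph{retired}. A retired point keeps its current code and takes no part in later rounds. The set $C_\ell(Q)$ of \emph{candidates} of a probe $Q$ consists of the points whose code has at least $\ell$ symbols, the first $\ell$ of which are accepted by $Q$.

A probe $Q$ is \emph{live} in round $\ell$ if for every $j\le\ell$, the set $C_j(Q)$ has at most $L_j$ points, and fewer than $L_j/M^3$ of them are near $Q$. A point $x$ is \emph{aligned} with $Q=(b,r)$ if $\ip{x-\mu_x}{b-\mu_x}>\xi$. Round $\ell$ has three parts.
\begin{enumerate}
\item[(a)] \emph{Move the centers.} Start with an empty list $P_\ell$ of \emph{pivots}. While some live probe $Q=(b,r)$ has at least $L_\ell/M^3$ aligned points in $C_\ell(Q)$, append $Q$ to $P_\ell$, and for each of these points set
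\[ \mu_x\leftarrow\mu_x+\frac{\xi}{4\Delta^2}(b-\mu_x). \]
A probe may be appended more than once. For $j\le\ell$, let $P_{\ell,j}(x)$ be the sublist of the entries $Q$ of $P_\ell$ with $x\in C_j(Q)$.
\item[(b)] \emph{Quantize.} Draw a fresh codebook, and quantize each $x$ around $\mu_x$. The new symbol of $x$ consists of $(a,\lambda)$ and the \emph{ranks within $P_{\ell,\ell}(x)$} of the entries that moved $\mu_x$ in this round. A probe accepts the symbol if it accepts $(a,\lambda)$.
\item[(c)] \emph{Retire.} Retire $x$ if $|P_{\ell,j}(x)|>M^4L_j/L_\ell$ for some $j\le\ell$. If $\ell<h$, group the remaining points by their code extended with the new symbol, and retire every group of fewer than $N/(mM^{\ell+1})$ points. All other points append their symbol.
\end{enumerate}
Given the codebooks and the pivots, a code can be decoded from left to right. Its first $\ell$ symbols determine which probes accept them, and hence determine $P_{\ell,\ell}(x)$. The ranks in the next symbol then determine the next center. In particular, $P_{\ell,j}(x)$ depends on $x$ only through its first $j$ symbols.

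\paragraph{Step 5: Overflow.}
The landmarks and the retired points form the \emph{overflow}, which we store exactly. We use the following result of~\cite[Theorem 1.1]{ALRW17}. For $n'$ points in $\R^k$ and a radius $r$, there is a data structure with space $(n')^{1+o(1)}+O(kn')$ and query time $(n')^{1-1/\kappa(c_0)+o(1)}+k(n')^{o(1)}$ that, with constant probability, returns a point within $c_0r$ of the query whenever there is one within $r$.

Define the \emph{scales} $r_i=(1+\eta)^i/2$ for $0\le i\le I$, where $I$ is least with $r_I\ge c\Phi/\eta$. Build $O(\log n)$ copies of this data structure on the overflow for each scale, and a sorted list for exact matches. With high probability the closest point returned, which we call the \emph{overflow answer}, is a $(1+\eta)c_0$-approximate nearest neighbor within the overflow.

\paragraph{Step 6: Fingerprints.}
Order $X$ by repeatedly taking the point farthest from those already taken. Let $V_i$ be the shortest prefix such that every point is within $\eta r_i$ of $V_i$. Then $X=V_0\supseteq\cdots\supseteq V_I$, the points of $V_i$ are more than $\eta r_i$ apart, and $|V_I|=1$. A point $z\in V_i$ is \emph{active} at scale $i$ if $i=I$ or another point of $V_i$ is within $4r_i$ of $z$. (Using each point at only a few scales is a standard idea; see~\cite{HIM12,IW17,IRW17}.)

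A point $z$ gets a \emph{fingerprint} at scale $i$ if it is active at that scale, or if $R_z/(16c)\le r_i\le2cR_z/\eta$. In the manner of~\cite{KOR00,DIIM04}, the fingerprint consists of $F$ bits $\lfloor\ip gz/r_i+s\rfloor\bmod2$. They use $F$ independent pairs $(g,s)$, common to all points, with $g$ standard Gaussian and $s$ uniform in $[0,2]$. For two points at distance $\tau r_i$, the Fourier series of the triangle wave shows that a bit differs with probability
\[ f(\tau)=\E_{Z\sim N(0,1)}\,\mathrm{dist}(\tau Z,2\Z)=\frac12-\frac4{\pi^2}\sum_{j=1,3,5,\ldots}j^{-2}e^{-\pi^2j^2\tau^2/2}, \]
which is strictly increasing in $\tau$. A fingerprint \emph{matches} if it differs from that of $q$ in at most an $(f(1)+f(1+\eta))/2$ fraction of the bits.

Let $\Lambda$ be the bound on the shortlist length given in Lemma~\ref{lmm:time}. By Hoeffding's inequality we can take $F=O_\eta(\log(m\Lambda))$ so that, except with probability $1/(m\Lambda)$, a fingerprint matches if $\norm{q-z}\le r_i$ and does not match if $\norm{q-z}>(1+\eta)r_i$.

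\paragraph{The sketch.}
Call the ranks and radii in a code its \emph{side information}. For each cell with at least $m^3$ points, we sort the points lexicographically by their codes, and store:
\begin{itemize}
\item The codebooks and the pivot lists.
\item The trie of all code prefixes of length at most $h'$. Each node holds its last symbol and the interval of points whose codes extend it.
\item For each $\ell<K$, at each node of depth $j=\min(\ell,h)$, the list $P_{\ell,j}$ of that prefix, provided that its length is at most $M^4L_j/L_\ell$.
\item For each point, its index in $\{1,\ldots,n\}$, its code length, its side information, and its codeword indices $a$ from rounds $h'$ and later.
\end{itemize}
We also store the small cells, the overflow, the fingerprints, and the random choices of Steps 1, 2 and 6.

Cells are located by reducing their names injectively to $O(\log n)$ bits modulo a prime, and applying a minimal perfect hash function, which takes $O(n)$ bits and constant time~\cite{HT01}. An empty cell is mapped to an arbitrary record. This is harmless, since our bounds on time and list length hold for every probe in every record. To locate the variable-length records of cells and of fingerprints, we store their lengths in a prefix code, together with every $\lceil\log n\rceil$-th offset. This takes $O(n\log\log n)$ bits.

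Real numbers are stored with $O(\log(n\Phi))$ bits of precision. This changes the estimate in~\eqref{eq:test} and the probabilities $f(\tau)$ by $n^{-\Omega(1)}$, which the analysis absorbs. The encoder evaluates~\eqref{eq:test} from the stored values, exactly as the decoder does, so they agree on all ranks.

\paragraph{Search.}
To \emph{run a probe} $Q$ in a cell, compute $C_0(Q),C_1(Q),\ldots,C_K(Q)$ in turn, and stop as soon as $|C_\ell(Q)|>L_\ell$. For each $\ell<K$ that passes this check, report $M^4$ independent uniform members of $C_\ell(Q)$, if it is nonempty. If $\ell=K$ passes, report all of $C_K(Q)$. In a cell with fewer than $m^3$ points, report all of them.

Given $q$, in each class we visit every cell whose integer grid coordinates are within $\ell_1$ distance $2\zeta k$ of those of the cell containing $q$. In the coordinates of the visited cell, round $q$ to $b\in(\eta/\sqrt k)\Z^k$ with $\norm{q-b}\le\eta$. If $\norm b\le\Delta$, run all probes $(b,r)$. The reported points form the \emph{shortlist}.

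The \emph{score} of a shortlisted point is the least $r_i$ at which it has a matching fingerprint, or $\infty$ if there is none. The score of the overflow answer is its distance from $q$. We return a point of minimum score.

\section{Proofs}
\label{s:proofs}

We first prove that the search is correct, and then bound its space and time. In a cell with $N\ge m^3$ points we have $M^h\le N_0^\theta<M^{h+1}$ and $M^K\le N_0^\sigma<M^{K+1}$. Since $\sigma/\kappa_1=1-\theta(1-1/\kappa_1)$, it follows that
\begin{equation}\label{eq:levels}
Mm^3\le L_K\le m^4n^{\theta(1-1/\kappa_1)},\qquad L_h\le m^4n^{1-\theta/\kappa_1},\qquad M^hp^{h-K}\le N_0 .
\end{equation}

\begin{lemma}\label{lmm:test}
Fix a point $x$, a center $\mu$ and a probe $(b,r)$ with $\norm{x-\mu},\norm{b-\mu}=O(1)$. Let $D=\norm{x-b}$, and let $A$ be twice the area of the triangle with vertices $x,\mu,b$. Quantize $x$ around $\mu$ with a random codebook.
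\begin{enumerate}
\item[(a)] If $D\le r$, the probe accepts with high probability.
\item[(b)] If $D\ge c_0r$ and $2A\le\omega D^2$ for some $\omega\ge1$, the probe accepts with probability at most $M^{-(1-\xi)(\alpha-2\xi)^2/\omega^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A standard Gaussian lies in $[t,t+1]$ with probability at least $e^{-(t+1)^2/2}/\sqrt{2\pi}=M^{-1+\xi-o(1)}$. So a suitable codeword exists except with probability $\exp(-M^{\xi/2})\le1/(2M)$. Condition on the components of all codewords along $e$, and suppose that it exists. This fixes $a$, and the component $g_a^\perp$ orthogonal to $e$ is still a standard Gaussian in $e^\perp$.

Both $\lambda$ and $\lambda\ip{g_a}e/t$ equal $\norm{x-\mu}+O(1/t)$. Hence the left-hand side of~\eqref{eq:test} is $D^2+G+O(1/t)$, where $G=-(2\lambda/t)\ip{g_a^\perp}{b-\mu}$ is a centered Gaussian with standard deviation at most $2A/t$. For large $n$ the term $O(1/t)$ is at most $\xi/2$ in absolute value.

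In case (a), rejection requires $G>\xi/2$, which has probability $e^{-\Omega(t^2)}=n^{-\Omega(1)}$. In case (b), acceptance requires
\[ -G\ge D^2-r^2-2\xi\ge(\alpha-2\xi)D^2, \]
where we used $D\ge c_0r\ge1$. This has probability at most $\frac12\exp(-t^2(\alpha-2\xi)^2/(2\omega^2))$, which is half the claimed bound. The other half is at least $1/(2M)$, and covers the event that no suitable codeword exists.
\end{proof}

The centers stay in the convex hull of the origin and the pivots, so $\norm{b-\mu_x}\le2\Delta$ for every probe. Therefore each move in Step 4(a) decreases $\norm{x-\mu_x}^2$ by at least
\[ 2\cdot\frac{\xi}{4\Delta^2}\cdot\xi-\Big(\frac\xi{4\Delta^2}\Big)^2\cdot4\Delta^2=\frac{\xi^2}{4\Delta^2}. \]
This is the usual progress argument for perceptron and core-set algorithms (compare~\cite{BC03}). Initially $\norm{x-\mu_x}^2\le\Delta^2$, so \emph{each center moves at most $J$ times over all rounds}. In particular, Step 4(a) terminates.

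\begin{lemma}\label{lmm:cell}
Fix a cell, a probe $Q=(b,r)$, and a point $y$ of the cell with $\norm{y-b}\le r$. When $Q$ is run, with high probability one of the following holds: $y$ is retired; $y$ is reported; or at least $m$ points of the cell are near $Q$ and one of them is reported.
\end{lemma}

\begin{proof}
We may assume that $N\ge m^3$. Let $Z_\ell=|C_\ell(Q)|$ if $Q$ is live in all rounds before $\ell$, and $Z_\ell=0$ otherwise. We claim that $\E Z_\ell\le Np^\ell$. This is clear for $\ell=0$.

Condition on the codebooks of the rounds before $\ell$, which determine the outcome of Step 4(a) in round $\ell$. Suppose that $Q$ is live in this round. Fewer than $L_\ell/M^3$ of its candidates are near it, and after Step 4(a) fewer than $L_\ell/M^3$ are aligned with it. For any other candidate $x$, put $u=x-\mu_x$ and $v=b-\mu_x$. Then
\[ 2A\le\norm u^2+\norm v^2=D^2+2\ip uv\le(1+2\xi)D^2 . \]
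By Lemma~\ref{lmm:test}(b) and~\eqref{eq:xi}, the new symbol of $x$ is accepted with probability at most $p/3$. Retirement only removes candidates. Since $p\ge1/M$,
\[ \E Z_{\ell+1}\le\frac p3\,\E Z_\ell+\frac{2L_\ell}{M^3}\le\frac{Np^{\ell+1}}3+\frac{2Np^\ell}{M^2}\le Np^{\ell+1}, \]
which proves the claim.

By Markov's inequality, $Z_\ell\le L_\ell$ for all $\ell\le K$, except with probability $(K+1)/M$. By Lemma~\ref{lmm:test}(a), with high probability $Q$ accepts every symbol of $y$. Assume both events. If $Q$ is live in all rounds, the search reports all of $C_K(Q)$, which contains $y$ unless $y$ is retired.

Otherwise let $\ell$ be the first round in which $Q$ is not live. Since $|C_\ell(Q)|=Z_\ell\le L_\ell$, the search samples from $C_\ell(Q)$, and this set must contain at least $L_\ell/M^3$ near points. That is at least $m$ points by~\eqref{eq:levels}, and at least an $M^{-3}$ fraction of the set. The $M^4$ samples miss them with probability at most $e^{-M}$.
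\end{proof}

\begin{lemma}\label{lmm:shortlist}
Fix $q$ and $y\in X$, and let $D=\norm{q-y}$. With high probability one of the following holds.
\begin{enumerate}
\item[(i)] The shortlist contains $y$.
\item[(ii)] The overflow answer is within $c_1D$ of $q$.
\item[(iii)] The shortlist contains a point $z\notin S$ with $\norm{q-z}\le c_1D$ and $R_z/(16c)\le D\le2R_z/\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $D\ge R_y/\eta$, then a landmark is within $(1+\eta)D$ of $q$, and (ii) holds. Otherwise $y$ belongs to a class, and in the units of that class $D<16c/\eta$.

Consider the absolute differences between the grid coordinates of the cells of $q$ and $y$. These $k$ variables are independent, and each takes one of two consecutive integer values. Their sum has expectation $\norm{q-y}_1\cdot2\sqrt k/\Delta\le2kD/\Delta\le\zeta k$. By Hoeffding's inequality, the cell of $y$ is visited except with probability $e^{-2\zeta^2k}=n^{-\Omega(1)}$.

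In that cell $\norm{b-y}\le D+\eta\le\Delta/2$, so $\norm b\le\Delta$. Apply Lemma~\ref{lmm:cell} to the probe $(b,r)$ with the least $r\ge\norm{b-y}$. If $y$ is retired then (ii) holds, and if $y$ is reported then (i) holds. In the remaining case a near point $z$ is reported, and~\eqref{eq:sparse} gives $c_0r\ge4c$. Thus $r\ge4$. By the minimality of $r$ we have $r\le(1+\eta)(D+\eta)$, which also gives $D\ge1$. Therefore
\[ \norm{q-z}\le c_0r+\eta\le c_0(1+\eta)^2D+\eta D\le c_1D . \]
Since $8c\le R_z<16c$ and $1\le D<16c/\eta$, the rest of (iii) follows.
\end{proof}

\begin{lemma}\label{lmm:select}
With high probability the search returns a $(1+\eta)^8c_0$-approximate nearest neighbor.
\end{lemma}

\begin{proof}
The randomness of the fingerprints is independent of the shortlist, and at most $\Lambda(I+1)$ of them are examined. Since $I=n^{o(1)}$, with high probability they all behave as stated in Step 6. Then the returned point $z^*$ is within $1+\eta$ times its score of $q$.

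Let $r^*$ be the distance from $q$ to its nearest neighbor, and let $i$ be least with $(1-\eta)r_i\ge r^*$. Let $y\in V_i$ be within $\eta r_i$ of that neighbor, so that $D=\norm{q-y}\le r_i$. If $r^*\ge1$ then $r_i\le(1+\eta)^3r^*$. If $r^*=0$ then $i=0$ and $D=0$. In both cases $D\le(1+\eta)^3r^*$. Apply Lemma~\ref{lmm:shortlist} to $y$.

In case (iii) we have $D\ge1$, so the least scale that is at least $c_1D$ is at most $(1+\eta)c_1D\le cD$. It therefore lies in $[R_z/(16c),2cR_z/\eta]$, and $z$ has a matching fingerprint at that scale. Hence in cases (ii) and (iii) some point has score at most $(1+\eta)c_1D$, and $\norm{q-z^*}\le(1+\eta)^2c_1D\le(1+\eta)^8c_0r^*$.

In case (i) we show that $\norm{q-z^*}\le(1+\eta)r_i$. This suffices, because for $r^*=0$ the bound is less than $1$ and forces $z^*=q$. If $y\in V_j$ is not active at scale $j$, then $j<I$ and $y\in V_{j+1}$, since otherwise another point of $V_j$ would be within $\eta r_{j+1}$ of $y$. So there is a least $i'\ge i$ at which $y$ is active, and $y\in V_j$ for $i\le j\le i'$. The score of $y$ is at most $r_{i'}$, whence $\norm{q-z^*}\le(1+\eta)r_{i'}$. If $i'=i$ we are done.

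Otherwise $\norm{z^*-y}\le(1+\eta)r_{i'}+r_i\le3r_{i'-1}$. Suppose that $i\le j<i'$ and $\norm{z^*-y}\le3r_j$. The point of $V_j$ nearest to $z^*$ is within $4r_j$ of $y$, and as $y$ is not active, it is $y$ itself. Thus $\norm{z^*-y}\le\eta r_j$, which is at most $3r_{j-1}$ when $j>i$. Descending from $j=i'-1$ to $j=i$ gives $\norm{z^*-y}\le\eta r_i$, and so $\norm{q-z^*}\le(1+\eta)r_i$.
\end{proof}

\subsection{Sketch Size and Running Time}

The next lemma contains the double counting argument that makes the centers almost free.

\begin{lemma}\label{lmm:count}
In a cell with $N\ge m^3$ points, $|P_\ell|\le JNM^3/L_\ell$ for every $\ell$, the side information takes at most $H=M^{5J}$ values, and $O(N/M)$ points are retired.
\end{lemma}

\begin{proof}
Each entry of $P_\ell$ moves at least $L_\ell/M^3$ centers, and there are at most $JN$ moves in total. This gives the first claim.

A point that passes the first rule of Step 4(c) has $|P_{\ell,\ell}(x)|\le M^4$. Each of its at most $J$ moves is therefore described by a round and a rank of at most $M^4$. Each radius takes $O(\log n)$ values. So the side information takes at most $(KM^4+1)^J\cdot O(\log n)^K\le H$ values, and there are at most $HM^j$ possible prefixes of length $j$.

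Every pivot $Q\in P_\ell$ is live in round $\ell$, so $|C_j(Q)|\le L_j$ for $j\le\ell$. Hence
\[ \sum_x|P_{\ell,j}(x)|\le\sum_{Q\in P_\ell}|C_j(Q)|\le JNM^3\,\frac{L_j}{L_\ell}. \]
For each of the $O(1)$ pairs $(j,\ell)$, the first rule thus retires at most $JN/M$ points. In round $\ell$ the second rule retires at most $HM^{\ell+1}\cdot N/(mM^{\ell+1})\le N/M$ points, since $HM\le m$.
\end{proof}

\begin{lemma}\label{lmm:size}
The fingerprints take $O_{c,\eta}(n\log(m\Lambda))$ bits. The rest of the sketch takes $(\sigma+O(\delta))\,n\log n$ bits.
\end{lemma}

\begin{proof}
Consider a cell with $N\ge m^3$ points. The entry of each point takes at most
\[ \log n+\log H+(K-h')\log M+O(1)\le(\sigma+O(\delta))\log n \]
bits. The trie has $O(HM^{h'})=O(HN_0)$ nodes. For each $\ell$, with $j=\min(\ell,h)$, the stored lists $P_{\ell,j}$ have total length at most $HM^j\cdot M^4p^{j-\ell}\le HM^4N_0\le N/m$, by~\eqref{eq:levels}. There are $O(M)$ codewords, and $O(NM^2/m^3)$ pivots by Lemma~\ref{lmm:count} and~\eqref{eq:levels}. Altogether these are $O(N/m)$ objects of $n^{o(1)}$ bits each, and they take $o(N)$ bits.

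Small cells take $\lceil\log n\rceil$ bits per point. By Lemma~\ref{lmm:count} the overflow has $n^{1-\Omega(1)}$ points, so all its $n^{o(1)}$ data structures take $o(n)$ bits. The random choices and the means of locating records take $o(n\log n)$ bits.

It remains to count the fingerprints. Let $w=O_\eta(1)$ be an integer with $\eta(1+\eta)^w\ge8$, and put $V_j=V_I$ for $j>I$. Fix $i<I$. The points of $V_{i+w}$ are more than $8r_i$ apart. So each of them that is active at scale $i$ has a point of $V_i\setminus V_{i+w}$ within distance $4r_i$, and these points are distinct. Hence at most $2(|V_i|-|V_{i+w}|)$ points are active at scale $i$, and the sum over all scales is at most $2wn+1$. The second rule of Step 6 adds $O_{c,\eta}(1)$ fingerprints per point. Each fingerprint, with its scale, takes $F+O(\log I)=O_\eta(\log(m\Lambda))$ bits.
\end{proof}

\begin{lemma}\label{lmm:time}
If $\Delta$ is large enough in terms of $c,\eta,\delta$, then the shortlist has length at most $\Lambda=n^{\theta(1-1/\kappa_1)+O(\delta)}$, and the search takes time $n^{1-\theta/\kappa_1+O(\delta)}$. The sketch is constructed in polynomial time.
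\end{lemma}

\begin{proof}
With $s=\lfloor2\zeta k\rfloor$, the search visits at most $2^s\binom{k+s}s=2^{O(k\zeta\log(1/\zeta))}$ cells in each class. We take $\Delta$ so large that this is at most $m$. There are $n^{o(1)}$ classes, and $O(1)$ probes are run in each cell. A probe reports at most $m^3$ points in a small cell, and at most $L_K+KM^4$ in any other. The bound on $\Lambda$ follows from~\eqref{eq:levels}.

Consider one probe $Q$. For $\ell\le h$ we represent $C_\ell(Q)$ by a set of trie nodes of depth $\ell$, whose intervals allow us to count it and sample from it. By Step 4(c), each such node holds at least $N/(mM^\ell)$ points. So if $|C_\ell(Q)|\le L_\ell$, the number of nodes is at most
\[ mM(Mp)^\ell\le mM(Mp)^h\le mMN_0p^h\le L_h . \]
A node has at most $HM\le m$ children. For $\ell<h$, each child is tested in time $n^{o(1)}$ using the lists stored at its ancestors.

For $\ell\ge h$ we keep $C_\ell(Q)$ as an explicit list of at most $L_\ell$ points. The code of a point is recovered from its entry and a walk down the trie. If a candidate $x$ was not retired in round $\ell$, then $P_{\ell,h}(x)$ is stored and has length at most $M^4L_h/L_\ell$. We test its entries against the earlier symbols of $x$, whose centers we already know, to obtain $P_{\ell,\ell}(x)$. This gives the new center, and we then test the new symbol. The round takes time $L_\ell\cdot M^4(L_h/L_\ell)\cdot n^{o(1)}$.

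Thus a probe takes time $mL_hn^{o(1)}$, which is $n^{1-\theta/\kappa_1+O(\delta)}$ by~\eqref{eq:levels}. The overflow takes time $n^{1-1/\kappa(c_0)+o(1)}$ and the fingerprints take time $\Lambda n^{o(1)}$. Both are within the same bound.

Finally, in each cell the loop of Step 4(a) runs at most $JN$ times, and each iteration can be carried out by trying all $n^{O(1)}$ probes. The other steps clearly take polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\eta$ and $\kappa_1$ so that $\kappa_1\le\kappa+\gamma/2$. By Lemmas~\ref{lmm:size} and~\ref{lmm:time}, the sketch has $(\kappa_1+O_{c,\eta}(\theta+\delta))\,n\log n$ bits. Choose $\theta>0$ so small that this is at most $(\kappa+\gamma)n\log n$ for all $\delta\le\theta$. Then choose $\delta\le\theta$ so small that the query exponent $1-\theta/\kappa_1+O(\delta)$ is less than $1$. Correctness follows from Lemma~\ref{lmm:select}.
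\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Omit the fingerprints, and output the shortlist together with the overflow answer. Lemma~\ref{lmm:shortlist}, with $y$ the nearest neighbor of $q$, gives correctness. Lemmas~\ref{lmm:size} and~\ref{lmm:time} give the stated bounds when $\kappa_1-\kappa$ and $\delta$ are small enough.
\end{proof}

\subsection{Faster Queries}

We now prove Theorem~\ref{thm:fast}. Take $\theta=1$, so that $\sigma=1$ and the search takes time $n^{1-1/\kappa_1+O(\delta)}$. The sets $C_K(Q)$ are now too large for cheap fingerprints. We thin them with a second code, whose centers are described by explicit pointers. Let $\beta=\frac12\kappa^{-1/3}$.

\paragraph{Sketching algorithm.}
In each cell with $N\ge m^3$ points, give every point $x$ a second center $\nu_x$, initially its nearest landmark. For a probe $(b,r)$ put $u=x-\nu_x$ and $v=b-\nu_x$. Say that $x$ is \emph{exposed} to $b$ if
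\[ \norm u>2c,\qquad\norm v>2c,\qquad\ip uv>\beta\norm u\norm v . \]
While some $b$ has at least $m$ exposed points, store $b$, and for each of these points set $\nu_x\leftarrow\nu_x+\tau v$. Here $\tau$ is the power of two with $\beta\norm u/2<\tau\norm v\le\beta\norm u$, which takes $O(1)$ possible values. Each point stores a pointer to its landmark and, for each of its moves, $\tau$ and a pointer to $b$.

Let $K'$ be the least integer with $L_K\,p^{(1-\beta)^2K'}\le1$. Quantize each point around its final center $\nu_x$ with $K'$ fresh codebooks, and store the codebooks and the results.

\paragraph{Query algorithm.}
When a probe $Q$ would report $C_K(Q)$, it first discards the points for which it rejects one of the $K'$ new quantizations. It reports the survivors, or any $4m$ of them if there are more. The shortlist now has length $\Lambda=n^{O(\delta)}$, and we use this value in Step 6. The query time is still $n^{1-1/\kappa_1+O(\delta)}$.

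\paragraph{Analysis.}
We check that Lemma~\ref{lmm:cell} still holds, so that Lemmas~\ref{lmm:shortlist} and~\ref{lmm:select} do as well. Fewer than $m$ points are exposed to $b$, and by~\eqref{eq:sparse} fewer than $m$ have $D=\norm{x-b}<4c$. Every other point satisfies $2A\le D^2/(1-\beta)$. Indeed, $A$ is at most the product of any two sides of the triangle. If $\norm u$ or $\norm v$ is at most $2c\le D/2$, this gives $2A\le D^2$. Otherwise $\ip uv\le\beta\norm u\norm v$, so $D^2\ge2(1-\beta)\norm u\norm v\ge2(1-\beta)A$.

By Lemma~\ref{lmm:test}(b) and~\eqref{eq:xi}, such a point, if it is not near $Q$, survives with probability at most $p^{(1-\beta)^2K'}\le1/L_K$. The new codebooks are independent of $C_K(Q)$, which has at most $L_K$ points whenever it is reported. By Markov's inequality, with probability at least $1-1/m$ at most $3m$ survivors are not near $Q$. If the output is truncated, it then contains at least $m$ near points. If it is not, then by Lemma~\ref{lmm:test}(a) it contains the point $y$ of Lemma~\ref{lmm:cell} with high probability, whenever $y\in C_K(Q)$. This proves correctness.

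A move multiplies $\norm u^2$ by at most $1-\frac34\beta^2$. Initially $\norm u<16c$, and a point moves only while $\norm u>2c$. So each point moves $O(\beta^{-2})$ times, with an absolute constant. It follows that $O(\beta^{-2}N/m)$ vectors $b$ are stored, and that the pointers take $O(\beta^{-2}\log n)$ bits per point. By~\eqref{eq:levels}, the new codeword indices take
\[ K'\log M\le\frac{\kappa_1\log L_K}{(1-\beta)^2}+\log M\le\Big(\frac{\kappa_1-1}{(1-\beta)^2}+O(\delta)\Big)\log n \]
bits per point. Since $(1-\beta)^{-2}\le1+6\beta$, Lemma~\ref{lmm:size} gives a total of
\[ \big(\kappa_1+6\beta\kappa_1+O(\beta^{-2})+O_{c,\eta}(\delta)\big)\log n=\big(\kappa+O(\kappa^{2/3})\big)\log n \]
bits per point for small $\delta$. Taking $\kappa_1-\kappa$ and $\delta$ small enough makes the query exponent at most $1-1/\kappa+\gamma$. \qed

\subsection{Lower Bound}

We prove Theorem~\ref{thm:lower}, following the converse for identification systems~\cite{Tun09}. Here $I(\cdot\,;\cdot)$ denotes mutual information. We use the strong data processing inequality for the binary symmetric channel~\cite{AG76}: if $x$ is uniform in $\{0,1\}^d$, and $q$ is obtained by flipping each bit of $x$ with probability $(1-a)/2$, independently of everything else, then $I(W;q)\le a^2I(W;x)$ for every random variable $W$ jointly distributed with $x$.

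Fix $a$ with $1-1/c^2<a<1$. Draw $x_1,\ldots,x_n$ independently and uniformly from $\{0,1\}^d$, draw a uniform index $T$, and obtain $q$ from $x_T$ as above. Since $d=\omega(\log n)$, with probability $1-o(1)$ we have $\norm{q-x_T}^2=(\frac{1-a}2+o(1))d$ and $\norm{q-x_i}^2\ge(\frac12-o(1))d$ for all $i\ne T$. As $c^2(1-a)<1$, the index $T$ is then the only $c$-approximate nearest neighbor.

By averaging, fix the random bits of both algorithms so that the list contains $T$ with probability at least $s-o(1)$. Let $W$ be the sketch. Fano's inequality for lists gives
\[ I(T;q,W)\ge(s-o(1))\log(n/L)-1 . \]
On the other hand, $T$ is independent of $W$, and $T$ is also independent of $q$. Hence
\[ I(T;q,W)=I(T;q\mid W)\le I(T,W;q)=I(W;q\mid T)\le\frac{a^2}n\sum_{i=1}^nI(W;x_i). \]
Since the $x_i$ are independent, the last sum is at most the entropy of $W$, which is at most its maximum length plus one. So the sketch has at least $a^{-2}(s-o(1))\,n\log(n/L)-O(n)$ bits. Letting $a$ tend to $1-1/c^2$ completes the proof. \qed

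\end{document}
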